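# Constant and doubly logarithmic approximation for nearest neighbor search under edit distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two nearest neighbor data structures for $n$ strings of length $d$ under edit distance. The first has approximation $3+\varepsilon$, query time $\mathrm{poly}(d)$ and space $n^{\mathrm{polylog}\,d}$. Previously, a constant factor with this query time needed space $n^{d^{\Omega(1)}}$. The second has approximation $O(\log\log d)$, space $n^{1+\rho}$ and query time $n^{\rho}$, up to factors quasi-polynomial in $d$. The best previous factor with polynomial space and sublinear query time was $\mathrm{polylog}\,d$. We also show that the constant 3 is optimal in the asymmetric communication model, and that approximation $3-\varepsilon$ is SETH-hard.

## 1. Introduction

Let $X$ be the set of strings of length at most $d$ over an alphabet of size at most $d$. (For a larger alphabet, increase $d$.) Let $\mathrm{ed}$ denote edit distance. A *$c$-ANN data structure* preprocesses a set $P\subseteq X$ of $n\ge2$ strings. For each query $q\in X$, with probability at least $9/10$, it returns a member of $P$ within distance $c\cdot\min_{y\in P}\mathrm{ed}(q,y)$ of $q$.

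### Previous results

| Source | Approximation | Space | Query time |
|---|---|---|---|
| Indyk [I04] | $2^{O(1/\delta)}$ | $n^{O(d^\delta)}$ | $\mathrm{poly}(d)$ |
| Ostrovsky–Rabani [OR07] | $2^{O(\sqrt{\log d\log\log d})}$ | polynomial | $\mathrm{poly}(d)$ |
| McCauley [M19], radius $r$ | $c$ | $\tilde O(3^rn^{1+1/c}+dn)$ | $\tilde O(d3^rn^{1/c})$ |
| Andoni–Shekel Nosatzki [AS25] | $\mathrm{polylog}\,d$ | polynomial | sublinear in $n$ |

McCauley's bound beats a linear scan only for $r=O(\log n)$, and he asks whether the exponential dependence on $r$ can be removed. The factor $O(\log\log d)$ was known for non-repetitive strings [AIK09]. For lower bounds, Rubinstein [R18] showed under the Strong Exponential Time Hypothesis (SETH) that polynomial preprocessing and query time $n^{1-\delta}$ cannot achieve some factor $1+\varepsilon$ close to 1.

### New results

**Theorem 1.** For every fixed $\varepsilon>0$ there is a $(3+\varepsilon)$-ANN data structure with query time $\mathrm{poly}(d)$, and with space and preprocessing time $n^{O(\log^7d)}$.

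Splitting $P$ into small groups gives, for any fixed $\delta>0$, space $n^{1+\delta}\mathrm{poly}(d)$ and query time $n^{1-\Omega(1/\log^7 d)}\mathrm{poly}(d)$. Neither bound depends on the search radius.

**Theorem 2.** For every fixed $\rho\in(0,1)$ there is an $O(\log\log d)$-ANN data structure with query time $n^{\rho}U$, and with space and expected preprocessing time $n^{1+\rho}U$. Here $U=\exp(O(\log^6d\,\log\log d))$.

We have $U=n^{o(1)}$ whenever $d\le2^{(\log n)^{1/7}}$. In this range Theorem 2 improves the best known approximation exponentially.

**Theorem 3.** Fix $\varepsilon,\delta\in(0,1)$. The following hold for $(3-\varepsilon)$-ANN, even when $d\le 2^{(\log n)^\delta}$.

- (a) Under randomized SETH, no data structure has polynomial preprocessing time and query time $n^{1-\Omega(1)}$.
- (b) Suppose Alice holds $q$ and Bob holds $P$. In any bounded-error protocol, Alice sends $\Omega(\log^2n)$ bits or Bob sends $\Omega(\sqrt n)$ bits.

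The structure of Theorem 1 is a decision tree. It gives a protocol in which Alice sends $O(\log n\log^7d)$ bits and Bob sends $\mathrm{poly}(d)$ bits. By (b), 3 is the exact threshold for protocols of this cost.

**Limitations.** Theorem 2 does not supersede [AS25] for very long strings, such as $d=n^{\Omega(1)}$. Theorem 3 uses a growing alphabet. We do not decide whether a constant factor is possible with both polynomial space and query time $n^{1-\Omega(1)}$.

### The idea

We bound $\mathrm{ed}(x,\cdot)$ from below by a sum of local functions, one for each node of a binary tree over the positions of $x$. In these functions, each block of $x$ is replaced by a *distribution* over substrings of the data set. The lower bound holds for any choice of distributions, because their contributions telescope.

A minimax argument shows that some choice certifies half of the average distance within the data set. The factor 2 is lost only once, rather than at every level of the tree. Each distribution can then be replaced by polylogarithmically many samples, which gives Theorem 1. For Theorem 2 we choose the certificate stably, by minimizing relative entropy, and use it as a hash.

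**Borrowed tools.** Tree decompositions of edit distance appear in [OR07, AKO10]. Removing dense balls and halving an entropy at each increase of the radius follow the spirit of Indyk's $\ell_\infty$ structure [I01]. The role of average distances comes from [KNT21, B+25]. We also use Lagrangian decomposition, Maurey's sampling argument, information projections [C75] and exponential races (see [LA21]).

### Conventions

Assume $d=2^L$ with $L\ge2$. Note that $\log n\le\log|X|=O(dL)$. Hidden constants may depend on $\varepsilon$ and $\rho$. In Theorem 2, real arithmetic, including $\exp$, $\ln$ and random sampling, has unit cost.

Fix an integer $r\ge1$, and call two strings *near* if their distance is at most $r$. It suffices to return a point within $cr$ of $q$ whenever some point of $P$ is near $q$. Indeed, we can do this for every $r\le d$, check separately for an exact match, and keep the best answer.

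Write $B(p,R)$ for the closed ball in $X$. For distributions $\alpha,\beta$ on strings, let
$$\langle\alpha,\beta\rangle=\mathbb E_{a\sim\alpha,\,b\sim\beta}\,\mathrm{ed}(a,b),\qquad Q(\alpha)=\langle\alpha,\alpha\rangle,$$
where $a$ and $b$ are independent. We identify a string with its point mass, and a multiset with its uniform distribution.

## 2. Short certificates of distance

Take the complete binary tree with $d$ leaves. Its root is $o$, and the children of $v$ are $v0$ and $v1$. Let $V$ be the set of nodes other than the root and the leaves. An unqualified sum $\sum_v$ ranges over the internal nodes $V\cup\{o\}$.

A *cutting* of a string $w$ assigns a possibly empty string $w_v$ to each node, with $w_o=w$ and $w_v=w_{v0}w_{v1}$. We use two standard facts.

- Edit distance is *subadditive*: $\mathrm{ed}(ab,a'b')\le \mathrm{ed}(a,a')+\mathrm{ed}(b,b')$.
- Given a cutting of $x$, every $y$ has a *matching* cutting, meaning that $\mathrm{ed}(x_v,y_v)=\mathrm{ed}(x_{v0},y_{v0})+\mathrm{ed}(x_{v1},y_{v1})$ at every internal node. It is obtained by cutting an optimal alignment.

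Fix a string $p\in X$, an integer $1\le R\le 2d$, and a constant $\varepsilon\le1/100$ with $1/\varepsilon$ an integer. Put
$$\eta=\varepsilon/L,\qquad \Lambda=22R/\eta .$$

A *certificate* for $x\in X$ consists of:

- a cutting of $x$ whose leaf strings have length at most 1;
- a cutting of $p$;
- a distribution $\pi_v$ on $X$ for each $v\ne o$, with $\pi_v=x_v$ at the leaves.

For $v\neq o$, set $g_v(w)=\langle\pi_v,w\rangle$ and $\sigma_v=\langle\pi_v,p_v\rangle$. At the root, set $g_o=0$ and $\sigma_o=R$. For each internal node define
$$F_v(y)=\min_{w_0,w_1}\Big[g_{v0}(w_0)+g_{v1}(w_1)-g_v(w_0w_1)+\eta\,\mathrm{ed}(p_{v0},w_0)+\eta\,\mathrm{ed}(p_{v1},w_1)\Big].$$
The minimum is over pairs for which $w_0w_1$ is a contiguous substring of $y$. At the root we require $w_0w_1=y$. The minimizations at different nodes are independent of one another.

Finally, let $s_v$ be the least positive multiple of $1/d$ that is at least $\sigma_v+\sigma_{v0}+\sigma_{v1}$.

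**Lemma 4.** Every certificate for $x$ has the following properties.

- (a) If $\sum_{u\text{ leaf}}\sigma_u\le R$, then $\sum_vF_v(y)\le(1+\varepsilon)\,\mathrm{ed}(x,y)+\varepsilon R$ for all $y$.
- (b) $F_v(y)\ge-s_v$ for all $y$.
- (c) If $y\in B(p,R)$, then $\sum_v(F_v(y)-s_v)_+\le\varepsilon R$.

*Proof.* (a) Cut $y$ to match $x$, and use the pair $(y_{v0},y_{v1})$ at $v$. The $g$ terms telescope to $\sum_{u\text{ leaf}}\mathrm{ed}(x_u,y_u)=\mathrm{ed}(x,y)$. On each of the $L$ levels below the root, subadditivity bounds the sum of $\mathrm{ed}(p_v,y_v)$ by the corresponding sum over the leaves. That sum is at most $R+\mathrm{ed}(x,y)$. Now use $\eta L=\varepsilon$.

(b) At the root, $F_o\ge0$. For every $u\ne o$, the triangle inequality gives
$$|g_u(w)-\mathrm{ed}(p_u,w)|\le\sigma_u. \tag{1}$$
For $v\in V$, apply (1) at $v,v0,v1$ and use subadditivity.

(c) Cut $y$ to match $p$, and use $(y_{v0},y_{v1})$ at $v$. By (1), $F_v(y)\le s_v+\eta\,\mathrm{ed}(p_v,y_v)$. At the root this uses $\mathrm{ed}(p,y)\le\sigma_o$. On each of the $L$ internal levels, the distances $\mathrm{ed}(p_v,y_v)$ sum to $\mathrm{ed}(p,y)\le R$. ∎

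The next lemma is the heart of the paper.

**Lemma 5.** Let $S$ be a multiset of strings, and let $Z\subseteq X$ contain all their substrings. Fix cuttings of $x$ and $p$ as above. There are distributions $(\pi_v)_{v\in V}$ on $Z$ such that
$$\mathbb E_{y\sim S}\sum_vF_v(y)-\eta\sum_{v\in V}\sigma_v\ \ge\ \tfrac12Q(S). \tag{2}$$

*Proof.* Consider a zero-sum game. The maximizer chooses $(\pi_v)_{v\in V}$. The minimizer chooses, for each internal $v$ and each $y\in S$, a distribution over the pairs allowed in $F_v(y)$.

Draw $y\sim S$ and then the pair $(w_0,w_1)$ at $v$. Let $\alpha_{v0}$, $\alpha_{v1}$ and $\beta_v$ be the laws of $w_0$, $w_1$ and $w_0w_1$. In particular $\beta_o=S$. The payoff is $\Gamma_1+\eta\Gamma_2$, where
$$\Gamma_1=\sum_{u\text{ leaf}}\langle x_u,\alpha_u\rangle+\sum_{v\in V}\big(\langle\pi_v,\alpha_v\rangle-\langle\pi_v,\beta_v\rangle\big),$$
$$\Gamma_2=\sum_{u\ne o}\langle p_u,\alpha_u\rangle-\sum_{v\in V}\langle p_v,\pi_v\rangle .$$
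For fixed $\pi$, the minimum payoff is the left side of (2). The payoff is affine in each player's strategy. By the minimax theorem, it suffices to give a good response to each strategy of the minimizer.

Respond with $\pi_v=(\alpha_v+\beta_v)/2$. The cross terms cancel:
$$\langle\pi_v,\alpha_v\rangle-\langle\pi_v,\beta_v\rangle=\tfrac12Q(\alpha_v)-\tfrac12Q(\beta_v).$$
At a leaf, the triangle inequality gives $\langle x_u,\alpha_u\rangle\ge\frac12Q(\alpha_u)$. At an internal node, subadditivity gives $Q(\beta_v)\le Q(\alpha_{v0})+Q(\alpha_{v1})$. Hence
$$\Gamma_1\ge\tfrac12\sum_{u\ne o}Q(\alpha_u)-\tfrac12\sum_{v\in V}Q(\beta_v)\ge\tfrac12Q(\beta_o)=\tfrac12Q(S).$$

Subadditivity also gives $\langle p_v,\beta_v\rangle\le\langle p_{v0},\alpha_{v0}\rangle+\langle p_{v1},\alpha_{v1}\rangle$. So both $\sum_{v\in V}\langle p_v,\beta_v\rangle$ and $\sum_{v\in V}\langle p_v,\alpha_v\rangle$ are at most $\sum_{u\ne o}\langle p_u,\alpha_u\rangle$. Therefore $\Gamma_2\ge0$. ∎

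### A small family of tests

Let $S$ be a multiset of $m=c_\varepsilon d^2$ strings from $B(p,R)$, where $c_\varepsilon$ is a sufficiently large integer constant. Let $Z$ consist of all single letters and all substrings of $p$ and of members of $S$. Then $|Z|\le(m+2)d^2$. Put
$$k=\big\lceil128(\varepsilon\eta)^{-2}\ln\big(4(m+2)d^2\big)\big\rceil=O(L^3).$$
Call a distribution *sparse* if it is an average of $k$ distributions, each supported on at most two strings and having rational probabilities with denominators at most $d^2$.

The *test* at $v$ is the function $f_v=\min(1,F_v/s_v)$. It is determined by the local data $p_{v0},p_{v1},\pi_v,\pi_{v0},\pi_{v1}$ and by whether $v$ is the root. It can be evaluated in time $\mathrm{poly}(d)$. It takes values in $[-1,1]$ by Lemma 4(b), whose proof uses only the local data.

Let $\mathcal T$ list all tests whose local data are strings in $Z$ and sparse distributions on $Z$, together with their negatives. We count tests by their descriptions. Then
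$$N:=|\mathcal T|\le N_0=2^{O(kL)}=2^{O(L^4)},$$
where $N_0$ depends only on $d$ and $\varepsilon$. For a distribution $\lambda$ on $\mathcal T$, write
$$\Phi_\lambda(y)=\Lambda\cdot\mathbb E_{f\sim\lambda}f(y).$$

A certificate $C$ is *admissible* if every $\pi_v$ is sparse and supported on $Z$, $\sum_{u\text{ leaf}}\sigma_u\le R$, and $\sum_vs_v\le\Lambda/2$. For such a certificate, let $\lambda_C$ put mass $s_v/\Lambda$ on each $f_v$ and spread the remaining mass uniformly over $\mathcal T$. The uniform part has mean zero, so
$$\Phi_C:=\Phi_{\lambda_C}=\sum_v\min(F_v,s_v).$$
Every entry of $\lambda_C$ is at least $1/(2N)$. We call a distribution with this property *smooth*.

Let $\mu$ be a distribution on $B(p,R)$. Call $S$ *representative* if $|\mathbb E_Sf-\mathbb E_\mu f|\le\varepsilon R/\Lambda$ for all $f\in\mathcal T$.

**Proposition 6.**

- (a) With probability at least $1/2$, a multiset $S$ of $m$ independent samples from $\mu$ is representative and satisfies $Q(S)\ge Q(\mu)-\varepsilon R$.
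- (b) If $C$ is admissible for $x$, then $\Phi_C(y)\le(1+\varepsilon)\,\mathrm{ed}(x,y)+\varepsilon R$ for all $y\in X$. Moreover, $\Phi_C\le3R$ on $B(p,R)$.
- (c) Given a representative $S$ and any $x\in B(p,R)$, one can find in expected time $\mathrm{poly}(d)$ an admissible certificate $C$ for $x$ with $\mathbb E_\mu\Phi_C\ge\frac12Q(S)-3\varepsilon R$.

*Proof.* (a) Replacing $Z$ by $X$ gives a family of $\exp(O(kdL))$ tests that contains $\mathcal T$ and does not depend on $S$. We have $\varepsilon R/\Lambda=\varepsilon^2/(22L)$. By Hoeffding's inequality and a union bound, $O(kdL^3)=O(dL^5\ln(md))$ samples suffice for failure probability $1/4$. Our $m$ is large enough.

Next, $\mathbb E\,Q(S)=(1-1/m)Q(\mu)$, and changing one sample changes $Q(S)$ by at most $4R/m$. McDiarmid's inequality gives the second claim with failure probability at most $1/4$.

(b) The first claim follows from Lemma 4(a). Admissibility and subadditivity give $\mathrm{ed}(x,p)\le R$, which implies the second.

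(c) Cut $x$ into letters and empty strings, and cut $p$ to match. Then $\sum_{u\text{ leaf}}\sigma_u\le R$. Maximizing the left side of (2) is a linear program of size $\mathrm{poly}(d)$: introduce a variable for each $F_v(y)$, bounded above by each expression in its minimum. By Lemmas 5 and 4(a), an optimal solution satisfies
$$\mathbb E_S\sum_vF_v\ge\tfrac12Q(S),\qquad \eta\sum_{v\in V}\sigma_v\le3R.$$
Round $\sigma_v$ up to a multiple $\bar\sigma_v$ of $1/d$. Then $\sum_{v\in V}\bar\sigma_v\le4R/\eta$.

For $v\in V$, consider the polytope of distributions $\pi$ on $Z$ with $\langle\pi,p_v\rangle\le\bar\sigma_v$. Each vertex is a point mass, or a two-point distribution for which the constraint is tight. Distances are integers at most $d$, so its probabilities have denominators at most $d^2$.

Write $\pi_v$ as a mixture of vertices. Sample $k$ vertices from the mixture, and let $\hat\pi_v$ be their average. By the triangle inequality, every vertex $\pi$ satisfies $|\langle\pi,w\rangle-\mathrm{ed}(p_v,w)|\le\bar\sigma_v$. By Hoeffding's inequality and the choice of $k$, with probability at least $1/2$,
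$$|\langle\hat\pi_v,w\rangle-\langle\pi_v,w\rangle|\le\varepsilon\eta\bar\sigma_v/8\quad\text{for all }w\in Z.$$
Resample until this holds, and replace $\pi_v$ by $\hat\pi_v$.

Each $g_v$ occurs in two of the functions $F_u$. So $\sum_vF_v(y)$ changes by at most $2(\varepsilon\eta/8)(4R/\eta)=\varepsilon R$ for every $y\in S$. The new certificate is admissible, because
$$\sum_vs_v\le R+8R/\eta+R+1\le\Lambda/2.$$
Truncating each $F_v$ at $s_v$ loses at most $\varepsilon R$ in total, by Lemma 4(c). Passing from $S$ to $\mu$ loses at most another $\varepsilon R$. ∎

## 3. Proof of Theorem 1

We obtain approximation $c=1+2/(1-40\varepsilon)=3+O(\varepsilon)$, which suffices after rescaling $\varepsilon$. The data structure is a tree. Each node has a candidate set, again called $P$. A query fails if it is sent to an empty or nonexistent child.

At a node, let $\Delta$ be the least radius such that some ball $B(p,\Delta)$ with $p\in P$ contains at least $\varepsilon|P|$ points of $P$. Fix such a $p$. Put $R=2\Delta$ and $P'=P\cap B(p,R)$. Let $y^*\in P$ be near $q$. The query follows the first rule that applies.

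1. If $\mathrm{ed}(q,p)\le cr$, return $p$.
2. If $\mathrm{ed}(q,p)>\Delta+r$, go to the child $P\setminus B(p,\Delta)$.
3. If $|P'|\le|P|/2$, go to the child $P'$.
4. Otherwise use a certificate, as described below.

Rule 2 retains $y^*$. If rules 1 and 2 do not apply, then $\Delta>(c-1)r$, which means
$$r<(\tfrac14-10\varepsilon)R.$$
Both $q$ and $y^*$ then lie within $\Delta+2r\le R$ of $p$. In particular, rule 3 retains $y^*$.

**Rule 4.** Let $\mu$ be uniform on $P'$. By the minimality of $\Delta$, each point of $P'$ has fewer than $\varepsilon|P|<2\varepsilon|P'|$ points at distance less than $\Delta$. Hence $Q(\mu)\ge(\frac12-\varepsilon)R$.

The node stores a sample $S$ with the properties in Proposition 6(a). These properties can be checked during preprocessing. By Proposition 6(b) and (c), the query can compute a certificate $C$ for $q$ with
$$\mathbb E_\mu\Phi_C\ge(\tfrac14-4\varepsilon)R,\qquad \Phi_C(y^*)\le(\tfrac14-8\varepsilon)R.$$
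Since $\Phi_C\le3R$ on $P'$, at least a $2\varepsilon/3$ fraction of $P'$ has $\Phi_C>(\frac14-6\varepsilon)R$. Call these points *exposed*.

The query samples $f_1,\dots,f_K$ independently from $\lambda_C$ and goes to the child
$$\Big\{y\in P':\ \frac\Lambda K\sum_{i=1}^Kf_i(y)\le(\tfrac14-7\varepsilon)R\Big\}.$$
We build this child in advance for every tuple in $\mathcal T^K$ for which its size is at most $(1-\varepsilon/3)|P|$.

**Analysis.** Every child has size at most $(1-\varepsilon/3)|P|$, so the depth is $H=O(\log n)$. By Hoeffding's inequality, some $K=O(L^2\log(2H))=O(L^3)$ has the following property. For each fixed $y$, the estimate $\frac\Lambda K\sum_if_i(y)$ is within $\varepsilon R$ of $\Phi_C(y)$, except with probability $\zeta=1/(60H)$.

Thus $y^*$ is lost with probability at most $\zeta$. By Markov's inequality, at least half the exposed points are removed, except with probability $2\zeta$. In that event the child is small enough to have been built. The total failure probability is at most $3\zeta H=1/20$.

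The expected query time is $H\cdot\mathrm{poly}(d)=\mathrm{poly}(d)$. Stopping at twenty times this bound adds failure probability at most $1/20$. The tree has at most $(N_0^K+2)^{H+1}=n^{O(L^7)}$ nodes, and the preprocessing time has a bound of the same form. ∎

## 4. Proof of Theorem 2

### 4.1 Parameters and recursion

Set $\varepsilon=1/100$. Choose a constant $b\ge8$ so large that
$$\frac{\rho b}{2z}\Big(\tfrac14e^{\rho z/16-6}-2\Big)\ge1\qquad\text{for all }z\ge b. \tag{3}$$
Define
$$\gamma=e^{-b}/8,\quad J=\lceil32/\rho\rceil,\quad K=\lceil2(b+4)(22L/\varepsilon^2)^2\rceil,\quad T=\lceil\log_2(K\ln N_0)\rceil,$$
$$t=2JT,\quad t'=t+\lceil1/(\rho\gamma)\rceil,\quad \xi=1/(Kt'),\quad c=60t'+1.$$
Then $K=O(L^2)$ and $c=O(\log L)=O(\log\log d)$.

A *split* of $P$ is a random family of disjoint subsets, called children, each of size at most $(1-\gamma)|P|$. It comes with a rule that sends each query $q$ to at most one child $P(q)$. The split is *efficient* if, for every $q$ and every $y\in P$ near $q$,
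$$\mathbb E\Big[\mathbf 1_{y\in P(q)}\,\big(|P|/|P(q)|\big)^\rho\Big]\ge1. \tag{4}$$

Each node of our tree either applies an efficient split or *removes a ball*. In the second case it stores a point $p\in P$ and a radius $\Delta\le(c-1)r$ with $|P\cap B(p,\Delta)|\ge\gamma|P|$. It returns $p$ if $\mathrm{ed}(q,p)\le\Delta+r$. Otherwise it continues with $P\setminus B(p,\Delta)$, which contains every point near $q$.

By (4) and induction on $|P|$, a query with a near point succeeds with probability at least $|P|^{-\rho}$. So $\lceil3n^\rho\rceil$ independent trees suffice. Each tree has depth $O(\log n)$, and the sets on each level are disjoint.

It remains to construct one node in expected time $|P|U$, with space $U$ and routing time $U$. Factors of $d$ and $\log n$ are absorbed into $U$.

**Lemma 7.** Suppose $h:X\to\mathbb R$ differs by at most 1 on near pairs. Suppose also that, for some $a$, each of the sets $\{h\le a\}$ and $\{h\ge a+1/(\rho\gamma)\}$ contains at least $\gamma|P|$ points of $P$. Then cutting at a uniformly random threshold between these two values is an efficient split.

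*Proof.* A near pair is separated with probability at most $\rho\gamma$. Both sides have size at most $(1-\gamma)|P|$. Finally, $(1-\rho\gamma)(1-\gamma)^{-\rho}\ge1$ by Bernoulli's inequality. ∎

### 4.2 Reduction to a single distance scale

For $y\in P$, let $\Delta(y)$ be the least radius of a ball around $y$ that contains at least $\gamma|P|$ points of $P$. Choose $p\in P$ uniformly. Put $\Delta=\Delta(p)$, $R=2\Delta$ and $P'=P\cap B(p,R)$.

- If $\Delta\le60t'r$, remove the ball $B(p,\Delta)$.
- Otherwise, if $|P'|\le\frac34|P|$, apply Lemma 7 to $h=\mathrm{ed}(p,\cdot)/r$.
- Otherwise, let $\mu$ be uniform on $P'$ and draw the sample $S$. Accept if $S$ is representative and $Q(S)\ge R/5$. If not, restart with a new $p$.

With probability at least $1/4$, at most $|P|/4$ points have $\Delta(y)<\Delta(p)$. In the third case this implies $Q(\mu)\ge\frac23(1-\frac43\gamma)\Delta\ge R/4$. By Proposition 6(a), the expected number of attempts is at most 8.

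From now on we have an accepted sample, with $|P'|>\frac34|P|$ and $R>120t'r$. The node stores $p$, $R$, $S$ and the numbers $\mathbb E_\mu f$ for all $f\in\mathcal T$.

### 4.3 A stable choice of certificate

The *score* of a certificate is $\sum_vs_v\mathbb E_\mu f_v$, with each term rounded down to a multiple of $\varepsilon/d$. Call an admissible certificate *good* if its score is at least $0.06R$. Rounding loses at most $\varepsilon\le\varepsilon R$, so by Proposition 6(c) every $x\in P'$ has a good certificate.

For $q\in X$ and an integer $j\ge0$, define
$$\mathcal C_j(q)=\mathrm{conv}\{\lambda_C:\ C\text{ is a good certificate for some }x\text{ with }\mathrm{ed}(x,q)\le jr\}.$$
These sets increase with $j$, and they are nonempty for $q\in P'$. By the triangle inequality,
$$\mathcal C_j(y)\subseteq\mathcal C_{j+1}(q)\quad\text{whenever $q$ and $y$ are near.} \tag{5}$$
For $j\le t'$ and $\lambda\in\mathcal C_j(q)$, goodness and Proposition 6(b) give
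$$\mathbb E_\mu\Phi_\lambda\ge0.06R,\qquad \Phi_\lambda(q)\le0.02R,\qquad\Phi_\lambda\le3R\ \text{ on }P'. \tag{6}$$

Let $D(\cdot\|\cdot)$ denote relative entropy, with natural logarithms.

**Lemma 8.** Given $q$, $j$ and a smooth distribution $\nu$, a deterministic algorithm running in time $\mathrm{poly}(N_0)$ either reports that $\mathcal C_j(q)$ is empty or finds $\lambda\in\mathcal C_j(q)$ such that
$$D(\lambda'\|\lambda)\le D(\lambda'\|\nu)-D(\lambda\|\nu)+\xi\qquad\text{for all }\lambda'\in\mathcal C_j(q). \tag{7}$$

*Proof.* We first show how to minimize a linear function over $\mathcal C_j(q)$. A linear function of $\lambda_C$ is a constant plus a sum of terms, each depending on the local data at one node. Also, $\mathrm{ed}(x,q)$ is the minimum of $\sum_{u\text{ leaf}}\mathrm{ed}(x_u,q_u)$ over cuttings of $q$.

We can therefore use dynamic programming from the leaves up. A state at $v$ records $\pi_v$, $p_v$, $q_v$ and four sums over the subtree of $v$:

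- the leaf distances $\mathrm{ed}(x_u,q_u)$;
- the leaf values $\sigma_u$;
- the weights $s_u$;
- the rounded score terms.

Each sum takes $\mathrm{poly}(d)$ values. All conditions on $C$ can be checked from the state at the root. So we can decide emptiness and minimize linear functions in time $\mathrm{poly}(N_0)$.

Now apply the Frank–Wolfe method to $D(\cdot\|\nu)$. Given the current $\lambda$, find $\lambda'\in\mathcal C_j(q)$ that minimizes
$$\sum_f(\lambda'(f)-\lambda(f))\ln\frac{\lambda(f)}{\nu(f)}=D(\lambda'\|\nu)-D(\lambda\|\nu)-D(\lambda'\|\lambda).$$
If the minimum is at least $-\xi$, then (7) holds. Otherwise move a fraction $\xi/(4N)$ of the way toward $\lambda'$.

On smooth distributions the Hessian of the objective has norm at most $2N$, and $\|\lambda'-\lambda\|_2^2\le2$. So each move decreases the objective by at least $\xi^2/(8N)$. The objective lies in $[0,\ln(2N)]$, so there are $\mathrm{poly}(N_0)$ moves. ∎

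Denote the output by $\lambda_j^\nu(q)$, and put $\Psi_j^\nu(q)=D(\lambda_j^\nu(q)\|\nu)$. If $\mathcal C_j(q)$ is empty, put $\Psi_j^\nu(q)=\infty$. Suppose $q$ and $y$ are near and $\mathcal C_j(y)$ is nonempty. Then (5) and (7) give
$$0\le D\big(\lambda_j^\nu(y)\,\|\,\lambda_{j+1}^\nu(q)\big)\le\Psi_j^\nu(y)-\Psi_{j+1}^\nu(q)+\xi. \tag{8}$$

### 4.4 Learning the reference distributions

We construct finitely supported distributions $W_0,\dots,W_T$ over smooth distributions $\nu$. Let $W_0$ be concentrated on the uniform distribution on $\mathcal T$.

Given $W_i$, define
$$G_{i,j}(q)=-\ln\mathbb E_{\nu\sim W_i}\,e^{-K\Psi_j^\nu(q)}\ \ge0.$$
When this is finite, define a probability distribution on *outcomes* $(\nu,f_1,\dots,f_K)$ by
$$M_{i,j}^q(\nu,f_1,\dots,f_K)=W_i(\nu)\,e^{G_{i,j}(q)-K\Psi_j^\nu(q)}\prod_{l=1}^K\lambda_j^\nu(q)(f_l).$$
Let $\bar M_{i,j}=\mathbb E_{y\sim\mu}M_{i,j}^y$, and let $\mathcal J_i=\{2Ji,\,2Ji+2,\dots,2Ji+2J-2\}$.

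To define $W_{i+1}$, choose $j\in\mathcal J_i$ and $l\in\{1,\dots,K\}$ uniformly, and draw an outcome from $\bar M_{i,j}$. Let $\nu'$ be the conditional law of $f_l$ under $\bar M_{i,j}$, given $(\nu,f_1,\dots,f_{l-1})$. It is a mixture of smooth distributions, so it is smooth. Let $W_{i+1}$ be the law of $\nu'$.

Each step multiplies the support size by at most $JKN^K$. So the number of outcomes is always at most $\exp(O(TK\ln N_0))=\exp(O(L^6\log L))$. All these objects can be computed by enumeration in time $|P|U$.

For $y\in P'$, put
$$a_i(y)=G_{i,2Ji}(y),\qquad I_i(y)=\mathbb E_{j\in\mathcal J_i}\,D(M_{i,j}^y\|\bar M_{i,j}).$$
The next lemma says that $a_i(y)$ controls the divergence between $y$ and a near query. It also says that $a_{i+1}(y)$ is small unless the outcome distinguishes $y$ from the rest of the data.

**Lemma 9.** Let $y\in P'$ and $i<T$.

- (a) If $q$ is near $y$, then $\mathbb E_{j\in\mathcal J_i}D(M_{i,j}^y\|M_{i,j+1}^q)\le a_i(y)/J+2$.
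- (b) $a_{i+1}(y)\le2I_i(y)+1$.

*Proof.* (a) Expand the logarithm of the ratio of the two distributions and apply (8). The $\Psi$ terms cancel. Since $K\xi\le1$, we get
$$D(M_{i,j}^y\|M_{i,j+1}^q)\le G_{i,j}(y)-G_{i,j+1}(q)+1.$$
Applying (8) with the roles of $q$ and $y$ exchanged gives $G_{i,j+2}(y)\le G_{i,j+1}(q)+1$. So the divergence is at most $G_{i,j}(y)-G_{i,j+2}(y)+2$. The sum over $j\in\mathcal J_i$ telescopes, and $G\ge0$.

(b) For distributions $M,\bar M$ and any function $\phi$, Jensen's inequality gives
$$-\ln\mathbb E_{\bar M}e^{-\phi}\le D(M\|\bar M)+\mathbb E_M\phi.$$
Apply this to the experiment defining $W_{i+1}$, with $M_{i,j}^y$ in place of $\bar M_{i,j}$ as the second measure. We obtain
$$a_{i+1}(y)\le I_i(y)+K\,\mathbb E_{j,l}\,\mathbb E_{M_{i,j}^y}\Psi^{\nu'}_{2J(i+1)}(y).$$
Since $\lambda_j^\nu(y)\in\mathcal C_{2J(i+1)}(y)$, inequality (7) gives $\Psi^{\nu'}_{2J(i+1)}(y)\le D(\lambda_j^\nu(y)\|\nu')+\xi$.

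Under $M_{i,j}^y$, the conditional law of $f_l$ given $(\nu,f_1,\dots,f_{l-1})$ is $\lambda_j^\nu(y)$. The chain rule for relative entropy therefore gives
$$\sum_{l=1}^K\mathbb E_{M_{i,j}^y}D(\lambda_j^\nu(y)\|\nu')\le D(M_{i,j}^y\|\bar M_{i,j}).$$
Combining these bounds proves (b). ∎

### 4.5 Hashing

For fixed $i$ and $j$, draw an independent rate-one exponential variable $E_u$ for each outcome $u$. Put each $y\in P'$ in the cell $\arg\min_uE_u/M_{i,j}^y(u)$. Send a query $q$ to the cell $\arg\min_uE_u/M_{i,j+1}^q(u)$. If that distribution is undefined, no point of $P'$ is near $q$, and the query stops.

**Lemma 10.** Let $y\in P'$ be near $q$. Write $A=M_{i,j}^y$, $A'=M_{i,j+1}^q$ and $\bar M=\bar M_{i,j}$. Then
$$\mathbb E\big[\mathbf 1_{\text{same cell}}\;\mu(\text{cell of }y)^{-\rho}\big]\ge\tfrac14\exp\big(\rho D(A\|\bar M)-2D(A\|A')-2\big).$$

*Proof.* Let $\theta_u$ be the probability that both $y$ and $q$ choose $u$. Integrating over $E_u$ gives
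$$\theta_u=\Big(\sum_{u'}\max\Big\{\frac{A(u')}{A(u)},\frac{A'(u')}{A'(u)}\Big\}\Big)^{-1}\ge\Big(\frac1{A(u)}+\frac1{A'(u)}\Big)^{-1}\ge\tfrac12\min\{A(u),A'(u)\}.$$
The expected $\mu$-measure of cell $u$ is $\bar M(u)$. Conditioned on both strings choosing $u$, its expected measure is thus at most $\bar M(u)/\theta_u$. By convexity of $z\mapsto z^{-\rho}$, the expectation in the lemma is at least
$$\sum_u\theta_u^{1+\rho}\bar M(u)^{-\rho}\ge\tfrac14\,\mathbb E_{u\sim A}\Big[\min\Big\{1,\frac{A'(u)}{A(u)}\Big\}^2\Big(\frac{A(u)}{\bar M(u)}\Big)^\rho\Big].$$
Now apply $\mathbb E\,Y\ge\exp(\mathbb E\ln Y)$, together with
$$\mathbb E_A\Big(\ln\frac A{A'}\Big)_+=D(A\|A')+\mathbb E_A\Big(\ln\frac{A'}A\Big)_+\le D(A\|A')+1.$$
The last inequality uses $(\ln z)_+\le z$. ∎

### 4.6 Constructing the split

Let $P_{\rm rest}=(P\setminus P')\cup\{y\in P':a_T(y)\le b\}$.

**Case 1: $|P_{\rm rest}|\le|P|/2$.** With probability $2^{-\rho}$, make $P_{\rm rest}$ the only child and send every query there. This alone gives (4) for $y\in P_{\rm rest}$.

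With the remaining probability, which is at least $\rho/2$, we hash. Choose $i\in\{0,\dots,T-1\}$ so that each $i$ has probability at least $2^{i-T}$. Choose $j\in\mathcal J_i$ uniformly and apply Section 4.5. The children are the nonempty cells of $\mu$-measure at most $1/2$.

Let $y\notin P_{\rm rest}$ be near $q$, and put $b_i=2^{T-i}b$. We have $a_0(y)\le K\ln N\le b_0$ and $a_T(y)>b_T$. So some $i<T$ satisfies
$$a_i(y)\le b_i\quad\text{and}\quad a_{i+1}(y)>b_i/2.$$
For this $i$, Lemma 9(b) gives $I_i(y)\ge b_i/8$. Average Lemma 10 over $j$, using Jensen's inequality and Lemma 9(a). The result is at least
$$\tfrac14\exp(\rho b_i/8-2b_i/J-6)\ge\tfrac14\exp(\rho b_i/16-6).$$
Discarding cells of measure above $1/2$ loses at most $2^\rho\le2$. This value of $i$ is used with probability at least $\rho b/(2b_i)$. Also $|P|/|\text{cell}|\ge1/\mu(\text{cell})$. So (3) gives (4).

**Case 2: $|P_{\rm rest}|>|P|/2$.** More than $|P|/4$ points of $P'$ now have $a_T(y)\le b$. Averaging over $W_T$, we find $\nu$ in its support with
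$$\sum_{y\in P'}e^{-K\Psi_t^\nu(y)}\ge e^{-b}|P|/4=2\gamma|P|.$$
Each term is at most 1, so at least $\gamma|P|$ terms are at least $\gamma$. The corresponding points satisfy $\Psi_t^\nu(y)\le(b+3)/K$.

Let $h(q)$ be the least $j\in\{0,\dots,t'\}$ such that
$$\Psi_j^\nu(q)\le(b+3)/K+j\xi,$$
and let $h(q)=t'+1$ if there is none. By (8), $h$ differs by at most 1 on near pairs. We have just shown that $h\le t$ on at least $\gamma|P|$ points.

Suppose $h(y)=j\le t'$, and let $\lambda=\lambda_j^\nu(y)$. Pinsker's inequality gives
$$\|\lambda-\nu\|_1\le\sqrt{2(b+4)/K}\le\varepsilon R/\Lambda.$$
Hence $|\Phi_\lambda-\Phi_\nu|\le0.01R$ everywhere, and (6) gives $\Phi_\nu(y)\le0.03R$. At least one such $y$ exists, so (6) also gives $\mathbb E_\mu\Phi_\nu\ge0.05R$ and $\Phi_\nu\le4R$ on $P'$.

It follows that $\Phi_\nu>0.03R$ on at least $|P'|/200\ge\gamma|P|$ points. All these points have $h=t'+1\ge t+1/(\rho\gamma)$. Lemma 7 now supplies an efficient split.

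In both cases the split takes space $U$, and a query is routed in time $U$. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

Notation in this section is independent of Sections 2–4.

**Proposition 11.** Fix $\varepsilon,\delta\in(0,1)$. For all large $k$ there are a number $r$ and maps $x,y$ from $\{0,1\}^k$ to strings with the following properties. The lengths and the alphabet size are at most $2^{k^\delta}$, and the maps are computable in time $2^{O(k^\delta)}$. If $a\cdot b=0$ over the integers, then $\mathrm{ed}(x(a),y(b))\le r$. Otherwise $\mathrm{ed}(x(a),y(b))>(3-\varepsilon)r$.

We simulate the sum-check protocol for inner product [AW09] inside edit distance. Such protocols were used for hardness of approximation in [R18, C+19]. Here the verifier's moves become averages of metrics, and the prover's moves become quotients by isometries.

The link between shifts and quotients goes back to Khot and Naor [KN06]. I recall a similar device of listing an orbit from a 2026 OpenAI manuscript on the $\ell_1$ distortion of edit distance, which I could not consult. No result from it is used.

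Say that a finite pseudometric space $(M,\tau)$ is *realized* with length $\ell$, scale $s$ and error $e$ if some map $\phi$ to strings of length exactly $\ell$ satisfies
$$\tau(u,v)\le \mathrm{ed}(\phi(u),\phi(v))/s\le\tau(u,v)+e.$$

**Lemma 12.** Suppose $(M,\tau)$ is realized with parameters $(\ell,s,e)$.

- (a) The product $M^t$, with the average of the coordinate distances, is realized with parameters $(3t\ell,ts,e)$.
- (b) Let $g$ be an isometry with $g^t=\mathrm{id}$, and let $e'>0$. Then $\tau'(u,v)=\min_j\tau(u,g^jv)$ is realized with parameters $(3T\ell,Ts,e+e')$, where $T=t+\lceil6t\ell/(se')\rceil$.

*Proof.* Consider two lists $A_1,\dots,A_T$ and $B_1,\dots,B_T$ of strings of length $\ell$, and give each index a *type*. For each type, form two guard strings $G,G'$ of length $\ell$ from $2\ell$ distinct new letters. Let $\mathbf A$ be the concatenation of the blocks $GA_iG'$, each with the guards of its type. Define $\mathbf B$ in the same way. We claim that
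$$\mathrm{ed}(\mathbf A,\mathbf B)\ge\sum_i\ \min_{j\text{ of the type of }i}\mathrm{ed}(A_i,B_j). \tag{9}$$

Cut an optimal alignment at the block boundaries of $\mathbf A$. If block $i$ costs at least $\ell$, it pays for its term. Otherwise some letter of its left guard and some letter of its right guard are matched to equal letters.

These two matches lie in blocks of $\mathbf B$ of the type of $i$. They lie in the same block $j$, since otherwise the stretches between the matches would differ in length by at least $3\ell$. The two stretches are therefore $A_i$ and $B_j$ with a common prefix and suffix attached. A common prefix or suffix does not change edit distance, so block $i$ costs at least $\mathrm{ed}(A_i,B_j)$. This proves (9).

For (a), list the encodings of the $t$ coordinates, with distinct types. Use (9) and subadditivity.

For (b), encode $u$ by the list $\phi(gu),\dots,\phi(g^Tu)$, with a single type. By (9), the distance is at least $Ts\,\tau'(u,v)$. For the upper bound, take a minimizing $j\in\{0,\dots,t-1\}$ and align block $i$ of $u$ with block $i+j$ of $v$. The unmatched blocks cost at most $6t\ell\le Tse'$. ∎

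If a finite abelian group acts by isometries, applying (b) to its generators in turn realizes the minimum over the whole group.

*Proof of Proposition 11.* Let $h=\lceil7/\delta\rceil$ and $m=\lceil k^{1/h}\rceil$, and pad the vectors with zeros to length $m^h$. Choose a prime $p=\Theta(m)$ with $p\ge18hm/\varepsilon$. Let $\mathbb F$ be the field with $p$ elements.

For $i=0,\dots,h$ we construct a pseudometric $\tau_i$ on $M_i=\{0,1\}\times\mathbb F^{m^i}\times\mathbb F$. Translations of the last coordinate will be isometries, and
$$\tau_i\big((0,a,u),(1,b,v)\big)\ \begin{cases}\le1&\text{if }a\cdot b=u-v,\\ \ge3(1-2m/p)^i&\text{otherwise.}\end{cases} \tag{10}$$

*Base.* Join $(0,a,u)$ to $(1,b,v)$ when $ab=u-v$. This graph is connected and bipartite, and its edge set $E$ has size $p^3$. Its shortest-path metric $\tau_0$ is translation invariant in the last coordinate and satisfies (10).

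To realize $\tau_0$, start with the Hamming metric on $\mathbb F_2^E$, which Lemma 12(a) realizes with length $3p^3$ and scale 1. Take the minimum over translations by the cycle space, using at most $p^3$ applications of Lemma 12(b). Map each vertex to the indicator of a path to it from a fixed root. The resulting distance between two distinct vertices is the least size of an edge set with odd degree exactly at those vertices. This equals their graph distance.

*Step.* Split $a\in\mathbb F^{m^{i+1}}$ into $m$ blocks. Let $\hat a(z)$ be the vector polynomial of degree less than $m$ whose values at $1,\dots,m$ are these blocks. Map
$$(\iota,a,u)\ \mapsto\ \big((\iota,\hat a(z),u/m)\big)_{z\in\mathbb F}\in M_i^p.$$
Let $H$ be the additive group of polynomials $f$ of degree at most $2m-2$ with $\sum_{z=1}^mf(z)=0$. It has $2m-2$ generators. It acts isometrically on $M_i^p$ by adding $f(z)$ to the last coordinate of entry $z$.

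Let $\tau_{i+1}$ be the average distance, minimized over $H$. Translation invariance is preserved. For the pair in (10), entry $z$ satisfies its equation exactly when $f(z)=f^*(z)$, where
$$f^*(z)=(u-v)/m-\hat a(z)\cdot\hat b(z).$$
If $a\cdot b=u-v$, then $f^*\in H$, and all entries satisfy their equations when $f=f^*$. Otherwise $f^*\notin H$, and each $f\in H$ agrees with $f^*$ at fewer than $2m$ points. This proves (10) for $i+1$.

*From $\mathbb F$ to the integers.* Index coordinates by $I\in\{0,\dots,m-1\}^h$. For $w\in\mathbb F^h$, put $a^w_I=a_I\prod_jw_j^{I_j}$. For binary $a$ and $b$, the polynomial $a^w\cdot b$ in $w$ is zero exactly when $a\cdot b=0$ over the integers. Otherwise it vanishes on at most an $hm/p$ fraction of $\mathbb F^h$, by the Schwartz–Zippel lemma.

Let $x(a)$ encode $((0,a^w,0))_w$ and let $y(b)$ encode $((1,b,0))_w$, in the average metric. The distance between these tuples is at most 1 for orthogonal vectors. Otherwise it is at least $3(1-3hm/p)\ge3-\varepsilon/2$.

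*Size.* We used Lemma 12 a total of $O(p^3)$ times. Choose $e'=\Theta(\varepsilon/p^3)$ so that the total error is at most $\varepsilon/10$. With $s$ the final scale, $r=s(1+\varepsilon/10)$ gives the required gap.

Each application triples $\ell/s$, so this ratio is always $2^{O(p^3)}$. Each application therefore multiplies the length by $2^{O(p^3)}$. The final length and alphabet size are $2^{O(p^6)}=2^{O(k^{6/h})}\le2^{k^\delta}$ for large $k$. The recursive encoding runs in time polynomial in the output length and $k$. ∎

*Proof of Theorem 3.* Apply Proposition 11 with $\delta/3$ in place of $\delta$ and with $k=\Theta(\log^2n)$.

(a) Under SETH, deciding whether two sets of $n$ vectors in $\{0,1\}^k$ contain an orthogonal pair requires time $n^{2-o(1)}$ [W05]. Suppose a $(3-\varepsilon)$-ANN structure has preprocessing time $n^C$, with $C\ge1$, and query time $n^{1-\kappa}$, with $\kappa\in(0,1)$.

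Encode both sets. Split one into groups of size $n'=n^{1/(2C)}$ and build a structure for each group. Query every group with every string of the other set, and verify the answers. This finds an orthogonal pair, if one exists, in time $(n^{3/2}+n^{2-\kappa/(2C)})\,n^{o(1)}$, a contradiction.

(b) In the partial match problem, Alice holds a pattern in $\{0,1,\star\}^k$ and Bob holds $n$ vectors in $\{0,1\}^k$. Pătraşcu [P11, Theorem 1] proves that, in any bounded-error protocol, Alice sends $\Omega(k)$ bits or Bob sends $\Omega(n^{1-\kappa})$ bits, for any fixed $\kappa>0$.

Encode Bob's symbols $0,1$ as $10,01$, and Alice's symbols $0,1,\star$ as $01,10,00$. Matching then becomes orthogonality. Proposition 11 reduces this to $(3-\varepsilon)$-ANN without communication. ∎
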